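\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\var}{var}

\title{Lower Bounds for Branch-and-Bound and\\ Tree-Like Cutting Planes on Random 3-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{random 3-CNF formula} of density $\Delta$ has $n$ variables and $\lfloor\Delta n\rfloor$ independent, uniformly chosen clauses. We show that for every constant $\Delta$, with high probability, every tree-like cutting-plane refutation of such a formula has $2^{\Omega(n)}$ lines, and every branch-and-bound refutation with general disjunctions has depth $\Omega(n/\log n)$. The first bound is optimal up to the constant in the exponent, and the second is optimal up to the logarithm. We also obtain exponential lower bounds for branch-and-cut trees that use $o(n/\log n)$ general disjunctions per path and split cuts of rank $o(n/\log n)$, and for cutting-plane refutations that store $o(n/\log n)$ inequalities at a time. The size of the coefficients is unrestricted throughout. These results can be seen as a cutting-plane counterpart, for tree-like proofs, of the resolution lower bound of Chv\'atal and Szemer\'edi~\cite{CS}.
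\end{abstract}

\section{Introduction}

Satisfiability is a basic test case for integer programming methods. A CNF formula $\Phi$ on $n$ variables is satisfiable exactly when the polytope
\begin{equation}\label{eq:P}
P(\Phi)=\Big\{x\in[0,1]^n \;:\; \sum_{j:\,x_j\in C}x_j+\sum_{j:\,\neg x_j\in C}(1-x_j)\ge 1\ \text{ for every clause } C \text{ of } \Phi\Big\}
\end{equation}
contains an integer point. A solver has two main tools for certifying that it does not. It can \emph{branch} on a disjunction $\ip{\pi}{x}\le\pi_0\,\vee\,\ip{\pi}{x}\ge\pi_0+1$ with $\pi\in\Z^n$ and $\pi_0\in\Z$, and it can add \emph{cuts}, that is, inequalities satisfied by all the remaining integer points. A branching is \emph{simple} if $\pi$ is a unit vector. Trees in which any $\pi$ may be used are called \emph{general} branch-and-bound (BB) trees, or Stabbing Planes proofs~\cite{SP}.

We ask how these tools perform on a typical instance. A \emph{random $k$-CNF formula of density $\Delta$} consists of $\lfloor\Delta n\rfloor$ clauses drawn independently and uniformly from the $2^k\binom nk$ clauses of width $k$. For $k=3$ and $\Delta\ge5.2$ it is unsatisfiable with high probability. Chv\'atal and Szemer\'edi~\cite{CS} proved in 1988 that resolution needs exponential size to certify this, and hence so does simple branching. The corresponding question for cutting planes has remained open, even for tree-like proofs. In this paper we settle the tree-like case.

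\subsection{Known bounds for general disjunctions and cutting planes}

\paragraph{Lower bounds for structured instances.}
Impagliazzo, Pitassi and Urquhart~\cite{IPU} showed how to bound the size of tree-like cutting-plane proofs through communication complexity. Beame et al.~\cite{SP} used communication to get a depth bound of $\Omega(n/\log^2n)$ for general BB trees on formulas composed with a gadget. Without gadgets, Dantchev et al.~\cite{DGGM} obtained depth bounds of order $\log n$ for several combinatorial principles. Dadush and Tiwari~\cite{DT} and Dey, Dubey and Molinaro~\cite{DDM} proved exponential size bounds for polytopes with exponentially many facets. Gl\"aser and Pfetsch~\cite{GP} proved a bound of $2^{n^{\Omega(1)}}$ for compact instances by interpolation.

\paragraph{Lower bounds for random formulas.}
When the clause width grows like $\log n$, exponential lower bounds for cutting planes are due to Fleming et al.~\cite{FPPR} and Hrube\v s and Pudl\'ak~\cite{HP}, with later improvements by Sokolov~\cite{Sok}. There are analogous results for general BB trees~\cite{GP} and for randomized communication~\cite{RSSY}. For constant width, linear lower bounds on the Chv\'atal rank are known~\cite{BGHMP}, but rank does not control tree size. For example, Tseitin formulas on expanders have linear rank and yet have BB trees of depth $O(\log^2n)$~\cite{SP}.

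The arguments for width $\log n$ divide the variables between two players, who must find a falsified clause. For random 3-CNF formulas of large constant density this task is trivial. By a union bound, every set of $n/2$ variables already spans an unsatisfiable subformula, so one of the players needs no help. Recently, de Rezende et al.~\cite{dREGR} developed a method for tree-like proofs based on signed measures, and asked whether it can give cutting-plane lower bounds for random formulas of constant width.

\subsection{Contributions and relation to earlier work}

\paragraph{Contributions.}
Fix $k\ge3$ and $\Delta>0$. We show that there is $c>0$ such that, with high probability, a random $k$-CNF formula of density $\Delta$ has the following properties (Corollaries~\ref{cor:cp} and~\ref{cor:bb}).
\begin{itemize}
\item Every tree-like cutting-plane refutation has at least $2^{cn}/n^{8}$ lines.
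\item Every cutting-plane refutation, tree-like or not, that stores at most $s$ inequalities at a time takes at least $2^{cn}/n^{8s}-1$ steps.
\item Every BB tree that makes at most $g$ non-simple branchings on each path, and uses split cuts of rank at most $\rho$, has at least $2^{cn}/n^{10(g+\rho+1)}$ leaves. In particular, every general BB tree has depth $\Omega(n/\log n)$.
\end{itemize}
We do not prove a size bound for BB trees of unrestricted depth, or for cutting-plane proofs that may store and reuse arbitrarily many inequalities. For random 3-CNF formulas these two problems remain open.

\paragraph{Comparison to previous results.}
\begin{enumerate}
\item \emph{Width three and every constant density:} The results of \cite{FPPR,HP,Sok,GP} need clause width $\Omega(\log n)$. We know of no earlier superpolynomial bound for tree-like cutting planes on random 3-CNF formulas, and of no earlier superlogarithmic bound on their general BB depth. Our results answer the question of~\cite{dREGR} for tree-like and for small-space refutations.
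\item \emph{Optimal exponent:} Every unsatisfiable formula has a tree-like refutation of size $2^{O(n)}$ and a BB tree of depth $n$. We match the first bound, and we match the second up to a factor $\log n$.
\item \emph{No gadgets and no condition on coefficients:} The proof uses only the expansion of the formula, and the signs of the literals may be arbitrary. Coefficients may have any size, and every sound inference from two premises is allowed.
\end{enumerate}

\paragraph{Techniques.}
Our leaf counting resembles the argument of Dey, Dubey and Molinaro~\cite{DDM} for the perturbed cross-polytope. They weigh each leaf by the number of 0/1 points it contains. A heavy leaf contains a point with many coordinates equal to $\frac12$, and such points are feasible. Hence all leaves are light, and there must be many of them.

For a formula with $m$ clauses, nonnegative weights cannot give a bound larger than $m$, because the $m$ falsifying subcubes cover the cube. We therefore use signed weights, following the pseudo-measure method of~\cite{dRPR,dREGR}. Half-integral coordinates appear here too. We set a sparse random set $W$ of coordinates to $\frac12$, that is, we average over them. On the other coordinates we use the pseudo-expectation of Grigoriev~\cite{Gri} and Schoenebeck~\cite{Sch} for a system of parity equations that implies all the clauses without help from $W$.

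This pseudo-expectation only applies to polynomials of low degree, and the indicator of a halfspace is not one. However, the indicator is a combination of exponentials $e^{\ii\ip{\theta}{x}}$ with small total coefficient. We replace each exponential by a polynomial, with an error that grows at an arbitrarily small exponential rate in the size of $\theta$. Averaging over $W$ damps the exponential at a fixed rate, which pays for this error. The polynomials come from analytic continuation of the noise operator, in the manner of Barvinok's interpolation method~\cite{Bar} and of~\cite{EI}. Other borrowed tools are credited where they are used.

\subsection{Roadmap and notation}

Section~\ref{sec:defs} defines cover trees, which capture all the kinds of refutation above. Section~\ref{sec:frame} shows that a suitable signed weight forces cover trees to be large. Section~\ref{sec:weights} constructs such a weight for every expanding formula, and Section~\ref{sec:random} applies this to random formulas.

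Throughout, $n$ is sufficiently large. We write $R_i\subseteq\{0,1\}^n$ for the subcube of points that falsify clause $i$. For a set $T$ of clauses, $\var(T)$ is the set of variables occurring in $T$. We identify $x\in\{0,1\}^n$ with $y=\ind-2x\in\{\pm1\}^n$ and put $y^S=\prod_{j\in S}y_j$. Polynomials are multilinear in $y$ and may have complex coefficients. The symbol $\oplus$ denotes symmetric difference, and $\|\cdot\|_q$ is the $L^q$ norm for the uniform distribution on the cube. For a real vector $\theta$ let
$$e_\theta(y)=e^{\ii\ip{\theta}{y}}=\prod_j(\cos\theta_j+\ii\,y_j\sin\theta_j),\qquad \sigma(\theta)=\sum_j\sin^2\theta_j .$$
Note that $\sigma(\theta-\theta')\le2\sigma(\theta)+2\sigma(\theta')$.

\section{Cover trees and notions of refutation}\label{sec:defs}

We first describe the refutations that we study. The \emph{axioms} of $\Phi$ are the inequalities in~\eqref{eq:P}, including the bounds $0\le x_j\le1$.

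\begin{definition}[Cutting planes]
A \emph{tree-like cutting-plane refutation} of $\Phi$ is a binary tree of linear inequalities, called lines. Its leaves are axioms, its root is $0\ge1$, and each inner line is satisfied by all 0/1 points that satisfy its two children.

A \emph{cutting-plane refutation in space $s$} maintains a set of at most $s$ inequalities. The set is initially empty and finally contains $0\ge1$. A step adds an axiom, deletes an inequality, or adds an inequality satisfied by all 0/1 points that satisfy the current set.
\end{definition}

\begin{definition}[BB trees with cuts]
A \emph{BB tree} is a full binary tree in which each inner node carries a disjunction $\ip{\pi}{x}\le\pi_0\vee\ip{\pi}{x}\ge\pi_0+1$ with integer data, and passes one side to each child. At a leaf, the axioms and the branching constraints on the path from the root have \emph{rank} $0$. A rational inequality has rank at most $\rho+1$ if it is valid for both sides of some such disjunction applied to a polyhedron defined by finitely many inequalities of rank at most $\rho$. The tree \emph{refutes $\Phi$ with cuts of rank $\rho$} if, at each leaf, finitely many inequalities of rank at most $\rho$ have no common real solution.
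\end{definition}

The case $\rho=0$ is ordinary general BB. Cuts added at inner nodes are covered as well, since the leaves inherit them.

\begin{definition}[Cover tree]
A set $A\subseteq\{0,1\}^n$ has \emph{width at most $w$} if it is the intersection of a subcube with a Boolean combination of $w$ halfspaces. The empty set has width $0$. A \emph{cover tree} of width $w$ for $A$ is a full binary tree of sets of width at most $w$ such that:
\begin{itemize}
\item the root is $A$;
\item every inner set is contained in the union of its two children;
\item every leaf is contained in some $R_i$.
\end{itemize}
A cover tree for $\Phi$ is a cover tree for $\{0,1\}^n$.
\end{definition}

Cover trees are a semantic form of the tree-like proofs with disjunctions of inequalities introduced by Kraj\'i\v cek~\cite{Kra}. We now check that they simulate the refutations above.

\begin{lemma}[Simulation]\label{lem:sim}
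Let $\Phi$ be a CNF formula.
\begin{enumerate}
\item A tree-like cutting-plane refutation with $N$ lines gives a cover tree of width $1$ with at most $N$ leaves.
\item A cutting-plane refutation in space $s$ with $N$ steps gives a cover tree of width $s$ with $N+1$ leaves.
\item Suppose a BB tree with $N$ leaves refutes $\Phi$ with cuts of rank $\rho$ and has at most $g$ non-simple branchings on each path. Then there is a cover tree of width $g+1$ with at most $N(2n+2)^{\rho+1}$ leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, replace each line by the set of 0/1 points that violate it.

For the second, let $A_j$ be the set of points that violate some inequality stored after step $j$. Then $A_0=\emptyset$, $A_N=\{0,1\}^n$, and each $A_{j+1}$ is contained in $A_j\cup R_i$ for some $i$.

For the third, label each node $v$ by the set $K_v$ of 0/1 points that satisfy its branching constraints. These sets have width at most $g$. Fix a leaf $v$. For an inequality $I$, let $H(I)$ be the set of points of $K_v$ that violate $I$; it has width at most $g+1$. Since $H(I+I')\subseteq H(I)\cup H(I')$, passing through partial sums shows the following. If $I$ is a nonnegative combination of at most $n+1$ inequalities, each having a cover tree with at most $L$ leaves, then $H(I)$ has a cover tree with at most $(n+1)L$ leaves.

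We claim that if $I$ has rank at most $\rho$, then $H(I)$ has a cover tree with at most $(2n+2)^\rho$ leaves. For $\rho=0$, the set $H(I)$ is contained in some $R_i$. For the induction step, write $I$ as $\ip ax\le b$ with integer data, and let $Q$ and $(\pi,\pi_0)$ be the polyhedron and disjunction from which it is derived. No point of $Q$ satisfies both $\ip\pi x\le\pi_0$ and $\ip ax\ge b+1$. By Helly's theorem and Farkas' lemma, the same is true with $Q$ replaced by a single nonnegative combination $I'$ of at most $n+1$ of its rows. The other side of the disjunction gives $I''$ in the same way. Then $H(I)\subseteq H(I')\cup H(I'')$, which proves the claim.

Finally, $0\ge1$ is a nonnegative combination of at most $n+1$ inequalities of rank at most $\rho$, and $H(0\ge1)=K_v$. Attaching the resulting cover tree at each leaf $v$ concludes the proof.
\end{proof}

\section{Framework for counting with signed weights}\label{sec:frame}

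In this section we reduce lower bounds for cover trees to the construction of a weight that is almost nonnegative on sets of small width. We measure functions on the cube by their \emph{Wiener norm}
$$\|F\|=\inf\Big\{\sum_a|\gamma_a| \;:\; F=\sum_a\gamma_a\,e_{\theta^a}\Big\},$$
where the infimum is over finite sums with complex coefficients. This norm satisfies $\|FG\|\le\|F\|\,\|G\|$, and it does not increase when some variables are fixed. We need the following classical fact.

\begin{fact}[\cite{MTT}]\label{fact:mtt}
The intersection of a halfspace with $\{0,1\}^n$ can be written as $\{x\in\{0,1\}^n:\ip ax\le b\}$ with $a\in\Z^n$, $b\in\Z$ and $\|a\|_\infty\le2^{O(n\log n)}$.
\end{fact}

\begin{lemma}\label{lem:norm}
If $A$ has width at most $w$, then $\|\ind_A\|\le n^{2w}$.
\end{lemma}

\begin{proof}
We have $y_j=-\ii\,e^{\ii\pi y_j/2}$, so $(1\pm y_j)/2$ has norm at most $1$. Hence so does the indicator of any subcube.

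Next consider a halfspace, written as in Fact~\ref{fact:mtt}. The values of $\ip ax$ lie among $L=2^{O(n\log n)}$ consecutive integers, so the halfspace is the preimage of an interval of $\Z/L\Z$. For $0<j<L$, the $j$-th Fourier coefficient of an interval has modulus at most $1/(L\sin(\pi j/L))\le1/(2\min\{j,L-j\})$. Each function $e^{2\pi\ii j\ip ax/L}$ is a unimodular multiple of some $e_\theta$. So the indicator of the halfspace has norm at most $2+\ln L\le n^2/2$.

The indicator of a Boolean combination of $w$ halfspaces is a sum of at most $2^w$ products of $w$ halfspace indicators. This gives the bound.
\end{proof}

\begin{definition}[$\eta$-weight]
An \emph{$\eta$-weight} for $\Phi$ is a real linear functional $\lambda$ on the real functions on $\{0,1\}^n$ such that:
\begin{itemize}
\item[(W1)] $\lambda(1)=1$;
\item[(W2)] $\lambda(\ind_{R_i})\le\eta$ for every clause $i$;
\item[(W3)] $\lambda(F^2)\ge-\eta\|F\|^2$ for every $F$.
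\end{itemize}
\end{definition}

\begin{lemma}[Counting lemma]\label{lem:count}
If $\Phi$ has an $\eta$-weight, then every cover tree of width $w$ for $\Phi$ has at least $1/(22\,\eta\,n^{8w})$ leaves.
\end{lemma}

\begin{proof}
Write $\lambda(A)$ for $\lambda(\ind_A)$ and let $\beta=n^{2w}$. An indicator equals its own square, so (W3) gives $\lambda(A)\ge-\eta\|\ind_A\|^2$ for every set $A$.

Let $A$ be an inner set with children $B$ and $C$. Then
$$\ind_B+\ind_C-\ind_A=\ind_{B\cap C}+\ind_{(B\cup C)\setminus A}.$$
By Lemma~\ref{lem:norm}, the two indicators on the right have norms at most $\beta^2$ and $4\beta^2$. Therefore $\lambda(A)\le\lambda(B)+\lambda(C)+17\eta\beta^4$.

If $A\subseteq R_i$ is a leaf, then $\|\ind_{R_i\setminus A}\|\le2\beta$. So $\lambda(A)\le\eta+4\eta\beta^2\le5\eta\beta^4$.

Summing over a tree with $N$ leaves gives $1=\lambda(\{0,1\}^n)\le22N\eta\beta^4$.
\end{proof}

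\section{Signed weights for expanding formulas}\label{sec:weights}

We call a formula \emph{$(r,\alpha)$-expanding} if $|\var(T)|\ge\alpha|T|$ for every set $T$ of at most $r$ clauses. This section proves our main technical result.

\begin{thm}\label{thm:weight}
For all $\Delta,\kappa>0$ there is $c>0$ with the following property. For large $n$, every $(\kappa n,1.99)$-expanding 3-CNF formula $\Phi$ with $n$ variables and at most $\Delta n$ clauses has a $2^{-cn}$-weight.
\end{thm}

All constants in this section depend only on $\Delta$ and $\kappa$.

\subsection{A face of bounded degree}

We begin by fixing the variables that occur in many clauses. This is a standard closure argument; see~\cite{AR}. Let $D=\lceil600\Delta/\kappa\rceil$ and $r=\kappa n/2$.

\begin{lemma}\label{lem:face}
There are a face of the cube, with set of free variables $V$, and a formula $\Psi$ on $V$ such that:
\begin{enumerate}
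\item $\Psi$ is $(r,1.98)$-expanding, its clauses have two or three variables, and each variable occurs in at most $D$ clauses;
\item on this face, each $R_i$ is either empty or the falsifying set of a clause of $\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_0$ be the set of variables that occur in more than $D$ clauses, so $|U_0|\le\kappa n/200$. Let $J$ be a largest set of at most $\kappa n$ clauses with $|\var(J)\setminus U_0|\le1.98|J|$; the empty set qualifies. Expansion gives $1.99|J|\le1.98|J|+|U_0|$, and hence $|J|\le r$.

Put $U=U_0\cup\var(J)$. By Hall's theorem the clauses of $J$ can be matched to distinct variables occurring in them, so some assignment to $U$ satisfies $J$. This assignment defines the face. Let $\Psi$ consist of the clauses outside $J$, with their literals on $U$ deleted. The second item is then clear.

If a nonempty set $T$ of at most $r$ clauses outside $J$ had $|\var(T)\setminus U|\le1.98|T|$, then $J\cup T$ would contradict the choice of $J$. So $\Psi$ is $(r,1.98)$-expanding. In particular, each of its clauses has at least two variables.
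\end{proof}

An $\eta$-weight for $\Psi$, applied to restrictions to the face, is an $\eta$-weight for $\Phi$. So from now on we work with $\Psi$. We write $E_i$ for the variables of its $i$-th clause, and $R_i$ for the falsifying set of that clause.

Join two variables if they occur in a common clause. Distances below refer to this graph, whose degrees are at most $2D$. Call a set of variables \emph{separated} if its elements have pairwise distances at least $6$. Let $t$ be the least power of two with $t\ge(2D+1)^{10}$, so that every ball of radius $10$ has at most $t$ elements. By greedy coloring, we can partition $V$ into classes $V_1,\dots,V_t$ such that distinct variables in one class have distance at least $11$.

The half-integral coordinates will form the following random set. Mark each variable independently with probability $1/t$. Let $W$ be the set of marked variables that have no other marked variable within distance $5$. This set is always separated.

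\begin{lemma}[Damping]\label{lem:damp}
For every $\theta\in\R^V$,
$$\E_W\prod_{v\in W}\Big(1-\tfrac18\sin^2\theta_v\Big)\le\exp\Big(-\frac{\sigma(\theta)}{32t^2}\Big).$$
\end{lemma}

\begin{proof}
Some class $V_p$ has $\sum_{v\in V_p}\sin^2\theta_v\ge\sigma(\theta)/t$. The balls of radius $5$ around its elements are disjoint, so the events $\{v\in W\}$ for $v\in V_p$ are independent. Each has probability at least $\frac1t(1-\frac1t)^{t-1}\ge\frac1{4t}$. Dropping the factors outside $V_p$, we bound the expectation by $\prod_{v\in V_p}(1-\frac1{32t}\sin^2\theta_v)$, and the claim follows.
\end{proof}

\subsection{Parity relaxations that avoid $W$}

We next adapt the construction of~\cite{Gri,Sch}. We need two additional properties: the clauses are satisfied whatever values $W$ takes, and each class is truly uniformly distributed. Let $\ell=\lfloor r/5\rfloor$.

\begin{proposition}\label{prop:pe}
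Let $W\subseteq V$ be separated. There are a partition $V\setminus W=Z\cup Y$, a point $\zeta\in\{\pm1\}^Z$, and a linear functional $\pE$ on the polynomials of degree at most $\ell$ in the variables $Y$, such that:
\begin{enumerate}
\item $\pE1=1$, $\pE y^S\in\{0,\pm1\}$ for $|S|\le\ell$, and $\pE|G|^2\ge0$ whenever $\deg G\le\ell/2$;
\item on polynomials in the variables of a single set $Y\cap V_p$, the functional $\pE$ is the uniform average;
\item $\pE[\ind_{R_i}(y_W,\zeta,\cdot)]=0$ for every clause $i$ and every $y_W\in\{\pm1\}^W$.
\end{enumerate}
\end{proposition}

For a set $T$ of clauses, let $\partial T=\bigoplus_{i\in T}(E_i\setminus W)$. The proof of the proposition rests on the following lemma.

\begin{lemma}\label{lem:boundary}
Let $W$ be separated and $|T|\le r$. Then $|\partial T|\ge0.4|T|$. Moreover, if $\partial T$ is contained in a single class, then each $j\in\partial T$ satisfies $\{j\}=\partial T'$ for some $T'\subseteq T$.
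\end{lemma}

\begin{proof}
Join two clauses of $T$ if they share a variable. The components have disjoint sets of variables, so we may assume that $T$ is connected. Let $s=|T|$. Call a variable \emph{private} if it occurs in exactly one clause of $T$. There are at least $2|\var(T)|-3s\ge0.96s$ private variables, and all of them lie in $\partial T\cup W$.

We claim that every separated set $X\subseteq\var(T)$ has $|X|\le\max\{1,0.4s\}$. Suppose $|X|\ge2$. Take a closed walk of length $2(s-1)$ around a spanning tree of $T$. For each $v\in X$, mark one visit to a clause containing $v$. If two marks are $h$ steps apart, then their variables have distance at most $h+1$, so $h\ge5$. Hence $5|X|\le2(s-1)$, proving the claim.

If $s\ge2$, we get $|\partial T|\ge0.96s-\max\{1,0.4s\}\ge0.4s$. If $s=1$, then $\partial T\ne\emptyset$, because the clause has at least two variables and at most one of them is in $W$.

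Finally, suppose $\partial T\subseteq V_p$. Then the private variables lie in the union of two separated sets, so $0.96s\le2\max\{1,0.4s\}$. This forces $s\le2$. Thus $\var(T)$ has diameter at most $2$, and $\partial T$ has only one element.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pe}]
Let $b_i\in\{\pm1\}$ be such that $y^{E_i\setminus W}=-b_i$ on $R_i$. Call $S\subseteq V\setminus W$ \emph{derivable} if $|S|\le\ell$ and $S=\partial T$ for some $T$ with $|T|\le r$. By Lemma~\ref{lem:boundary}, any such $T$ has $|T|\le2.5\ell\le r/2$. It is also unique, since the symmetric difference of two choices has size at most $r$ and empty boundary.

For $S\subseteq V\setminus W$ with $|S|\le\ell$, define $\pE y^S=\prod_{i\in T}b_i$ if $S=\partial T$ is derivable, and $\pE y^S=0$ otherwise. Suppose $S$ is derivable and $|S'|,|S\oplus S'|\le\ell$. Taking symmetric differences of the sets of clauses, we see that $S'$ is derivable if and only if $S\oplus S'$ is, and that
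\begin{equation}\label{eq:mult}
\pE y^{S\oplus S'}=\pE y^{S}\cdot\pE y^{S'}.
\end{equation}
In particular, derivability of $S\oplus S'$ is an equivalence relation on the sets of size at most $\ell/2$. Choose a representative $S_0$ in each equivalence class. For $G=\sum_S\widehat G(S)y^S$ of degree at most $\ell/2$, identity~\eqref{eq:mult} gives
$$\pE|G|^2=\sum_{S_0}\Big|\sum_{S\sim S_0}\widehat G(S)\,\pE y^{S\oplus S_0}\Big|^2\ge0 .$$

Let $Z$ be the set of $j$ such that $\{j\}$ is derivable, let $\zeta_j=\pE y_j$, and let $Y=V\setminus(W\cup Z)$. By~\eqref{eq:mult}, substituting $\zeta$ for $y_Z$ does not change the value of $\pE$. We restrict $\pE$ to polynomials in $Y$, and the first item holds.

By Lemma~\ref{lem:boundary}, a derivable subset of a class is contained in $Z$. So $\pE y^S=0$ for every nonempty $S\subseteq Y\cap V_p$ of size at most $\ell$. This is the second item.

For the third item, fix $y_W$ and let $G=\ind_{R_i}(y_W,\cdot)$, a polynomial of degree at most $3$. Then $b_i\,y^{E_i\setminus W}G=-G$. On the other hand, \eqref{eq:mult} gives $\pE[b_i\,y^{E_i\setminus W}G]=\pE G$. Hence $\pE G=0$.
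\end{proof}

Combining the first two items with H\"older's inequality for pseudo-expectations (compare~\cite{BKS}), we can bound $\pE$ by ordinary norms.

\begin{cor}\label{cor:holder}
For $p=1,\dots,t$, let $G_p$ be a polynomial of degree at most $\ell/t$ in the variables $Y\cap V_p$. Then $|\pE\prod_pG_p|\le\prod_p\|G_p\|_t$.
\end{cor}

\begin{proof}
We show by induction on $u=2,4,\dots,t$ that any $u$ polynomials of degree at most $\ell/u$ satisfy $|\pE\prod_pG_p|\le\prod_p(\pE|G_p|^u)^{1/u}$. The Cauchy--Schwarz inequality for $\pE$ gives
$$\Big|\pE\prod_{p\le u}G_p\Big|^2\le\pE\prod_{p\le u/2}|G_p|^2\cdot\pE\prod_{p>u/2}|G_p|^2 .$$
For $u=2$ this is the claim. For larger $u$, apply the induction hypothesis to each factor on the right. Finally, $\pE|G_p|^t=\|G_p\|_t^t$ by the second item of Proposition~\ref{prop:pe}.
\end{proof}

\subsection{Replacing exponentials by polynomials}

Set $\delta=1/(128t^2)$ and $d=\lfloor\ell/(2t)\rfloor$, and note that $d=\Omega(n)$. The next lemma is useful because $\delta$ is smaller than the damping rate in Lemma~\ref{lem:damp}.

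\begin{lemma}[Filter]\label{lem:filter}
There are a number $\e=2^{-\Omega(n)}$ and complex numbers $m_0,m_1,\dots$, with $m_0=1$ and $m_j=0$ for $j>d$, with the following property. On any set of variables, the linear operator given by $My^S=m_{|S|}\,y^S$ satisfies
$$\|Me_\theta-e_\theta\|_{2t}\le\e\,e^{\delta\sigma(\theta)}\qquad\text{for all }\theta .$$
\end{lemma}

\begin{proof}
For $z\in\mathbb C$, define the noise operator by $\mathcal N_zy^S=z^{|S|}y^S$. Then
$$\mathcal N_ze_\theta=\prod_j(\cos\theta_j+\ii z\,y_j\sin\theta_j).$$
With $v=\operatorname{Im}z$, the squared modulus of the $j$-th factor equals $1+\xi_j$, where
$$\xi_j=(|z|^2-1)\sin^2\theta_j-2v\,y_j\sin\theta_j\cos\theta_j .$$
Using $1+\xi\le e^\xi$ and $\cosh\xi\le e^{\xi^2/2}$, we get
$$\E(1+\xi_j)^t\le\exp\big((t(|z|^2-1)+2t^2v^2)\sin^2\theta_j\big).$$
The factors are independent. Therefore
\begin{equation}\label{eq:ellipse}
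\|\mathcal N_ze_\theta\|_{2t}\le e^{\delta\sigma(\theta)}\quad\text{for all } z\in\mathcal D:=\{z:\ |z|^2+2t(\operatorname{Im}z)^2<1+2\delta\}.
\end{equation}

The set $\mathcal D$ is an open ellipse containing $0$ and $1$. Let $\psi$ be a conformal map from the unit disc onto $\mathcal D$ with $\psi(0)=0$. Let $u_0=\psi^{-1}(1)$, and fix $\tau$ with $1<\tau<1/|u_0|$. The function $\varphi(u)=\psi(u_0u)$ is holomorphic near the disc $|u|\le\tau$ and maps it into $\mathcal D$. Also $\varphi(0)=0$ and $\varphi(1)=1$. The constant $\tau$ depends only on $t$.

For a function $F$ on the cube, expand $\mathcal N_{\varphi(u)}F=\sum_{h\ge0}u^hF_h$ and set $MF=\sum_{h\le d}F_h$. Thus $m_j$ is the sum of the Taylor coefficients of $\varphi^j$ of order at most $d$. Since $\varphi(0)=0$, we have $m_0=1$ and $m_j=0$ for $j>d$. Taking $u=1$ gives $F=\sum_hF_h$. For $F=e_\theta$, Cauchy's estimate and~\eqref{eq:ellipse} give $\|F_h\|_{2t}\le\tau^{-h}e^{\delta\sigma(\theta)}$. Summing over $h>d$ proves the lemma with $\e=\tau^{-d}/(\tau-1)$.
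\end{proof}

We may assume $\e\le\frac12$, so that $\|Me_\theta\|_{2t}\le2e^{\delta\sigma(\theta)}$. Given $W$, let $\M$ be the operator on functions of $y_Y$ that applies $M$ within each class:
$$\M y^S=\Big(\prod_{p=1}^t m_{|S\cap V_p|}\Big)\,y^S .$$
Its values are polynomials of degree at most $td\le\ell/2$. We now show that $\M$ is almost multiplicative from the point of view of $\pE$. Put $K=t\,4^t$.

\begin{lemma}\label{lem:product}
For all $\theta,\theta'\in\R^Y$,
$$\Big|\pE[\M e_{\theta-\theta'}]-\pE\big[\M e_\theta\cdot\overline{\M e_{\theta'}}\big]\Big|\le K\e\,e^{2\delta(\sigma(\theta)+\sigma(\theta'))}.$$
\end{lemma}

\begin{proof}
Let $f_p$ and $g_p$ be the factors of $e_\theta$ and $e_{\theta'}$ on $Y\cap V_p$. Let $h_p$ be the factor of $e^{2\delta(\sigma(\theta)+\sigma(\theta'))}$ contributed by these coordinates. Put $A_p=M(f_p\overline{g_p})$ and $B_p=Mf_p\cdot\overline{Mg_p}$. Both have degree at most $2d\le\ell/t$, and we must bound $|\pE\prod_pA_p-\pE\prod_pB_p|$.

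Lemma~\ref{lem:filter} and the inequality $\sigma(\theta-\theta')\le2\sigma(\theta)+2\sigma(\theta')$ give $\|A_p-f_p\overline{g_p}\|_t\le\e h_p$. Since $|f_p|=1$, we also have
$$\|B_p-f_p\overline{g_p}\|_t\le\|Mf_p-f_p\|_{2t}\,\|Mg_p\|_{2t}+\|Mg_p-g_p\|_{2t}\le3\e h_p .$$
Hence $\|A_p-B_p\|_t\le4\e h_p$, and $\|A_p\|_t,\|B_p\|_t\le4h_p$. Now write
$$\prod_pA_p-\prod_pB_p=\sum_{p=1}^tA_1\cdots A_{p-1}(A_p-B_p)B_{p+1}\cdots B_t$$
and apply Corollary~\ref{cor:holder} to each of the $t$ terms.
\end{proof}

\subsection{The weight}

For a function $F$ on $\{\pm1\}^V$, define
$$\Lambda(F)=\E_W\;\E_{y_W}\;\pE\big[\M\big(F(y_W,\zeta,\cdot)\big)\big].$$
Here $y_W$ is uniform on $\{\pm1\}^W$, and $Z,Y,\zeta,\pE$ are given by Proposition~\ref{prop:pe} for the set $W$. Averaging over $y_W$ is the same as setting $x_v=\frac12$ for all $v\in W$ in the multilinear extension of $F$. For exponentials we get
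\begin{equation}\label{eq:exp}
\Lambda(e_\theta)=\E_W\Big[\prod_{v\in W}\cos\theta_v\cdot e^{\ii\ip{\theta_Z}{\zeta}}\cdot\pE[\M e_{\theta_Y}]\Big].
\end{equation}

The main step is to show that $\Lambda$ is almost nonnegative on squares of short sums. For this we need an elementary way of factoring the cosines in~\eqref{eq:exp}.

\begin{lemma}\label{lem:cos}
Let $\Theta=\{0,\frac\pi4,\frac\pi2,\frac{3\pi}4\}$. For all real $a,b$,
\begin{align*}
\tfrac12\sum_{\phi\in\Theta}\cos(a-\phi)\cos(b-\phi)&=\cos(a-b),\\
\tfrac12\sum_{\phi\in\Theta}|\cos(a-\phi)\cos(b-\phi)|&\le1-\tfrac18\sin^2(a-b).
\end{align*}
\end{lemma}

\begin{proof}
We have $2\cos(a-\phi)\cos(b-\phi)=\cos(a-b)+\cos(a+b-2\phi)$. As $\phi$ ranges over $\Theta$, the last term takes the values $\pm\cos(a+b)$ and $\pm\sin(a+b)$. This gives the identity.

Let $u=|\cos(a-b)|$. The second expression equals
$$\tfrac12\max\{u,|\cos(a+b)|\}+\tfrac12\max\{u,|\sin(a+b)|\}\le\tfrac12+\tfrac12\max\{u,1/\sqrt2\}.$$
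Both $u$ and $1/\sqrt2$ are at most $1-\frac14\sin^2(a-b)$, which gives the inequality.
\end{proof}

\begin{proposition}\label{prop:short}
Let $F=\sum_{a=1}^N\gamma_a\,e_{\theta^a}$ with $|\gamma_a|\le1$ for all $a$. Then $\operatorname{Re}\Lambda(|F|^2)\ge-K\e N^3$.
\end{proposition}

\begin{proof}
For a set $W$ and $\phi\in\Theta^W$, define
$$\alpha_a=\prod_{v\in W}\frac{\cos(\theta^a_v-\phi_v)}{\sqrt2},\qquad \beta_a=\gamma_a\,\alpha_a\,e^{\ii\ip{\theta^a_Z}{\zeta}} .$$
By~\eqref{eq:exp} and the identity in Lemma~\ref{lem:cos},
\begin{equation}\label{eq:split}
\Lambda(|F|^2)=\E_W\sum_{\phi\in\Theta^W}\ \sum_{a,b}\beta_a\overline{\beta_b}\;\pE\big[\M e_{(\theta^a-\theta^b)_Y}\big].
\end{equation}

Fix $W$ and $\phi$, and let $a^*$ be an index that maximizes $|\alpha_a|$. We recenter all frequencies at $\theta^{a^*}$, which does not change their differences. So put $f_a=e_{(\theta^a-\theta^{a^*})_Y}$. If we replace $\pE[\M e_{(\theta^a-\theta^b)_Y}]$ by $\pE[\M f_a\cdot\overline{\M f_b}]$, then the inner sum in~\eqref{eq:split} becomes
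$$\pE\Big|\sum_a\beta_a\M f_a\Big|^2\ge0 .$$
By Lemma~\ref{lem:product}, this replacement changes the inner sum by at most
\begin{align*}
K\e\Big(\sum_a|\alpha_a|\,e^{2\delta\sigma(\theta^a-\theta^{a^*})}\Big)^2
&\le K\e N\sum_a\alpha_a^2\,e^{4\delta\sigma(\theta^a-\theta^{a^*})}\\
&\le K\e N\sum_{a,b}|\alpha_a\alpha_b|\,e^{4\delta\sigma(\theta^a-\theta^b)} .
\end{align*}
The first inequality is Cauchy--Schwarz. The second uses $\alpha_a^2\le|\alpha_a\alpha_{a^*}|$ and then bounds the term $b=a^*$ by the sum over all $b$.

It remains to sum over $\phi$ and average over $W$. By Lemmas~\ref{lem:cos} and~\ref{lem:damp}, and the choice of $\delta$,
$$\E_W\sum_\phi|\alpha_a\alpha_b|\le\E_W\prod_{v\in W}\Big(1-\tfrac18\sin^2(\theta^a_v-\theta^b_v)\Big)\le e^{-4\delta\sigma(\theta^a-\theta^b)} .$$
So each of the $N^2$ pairs $(a,b)$ contributes at most $K\e N$ to the total error.
\end{proof}

We are now ready to prove the theorem. Long sums are reduced to short ones by Maurey's sampling argument~\cite{Pis}.

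\begin{proof}[Proof of Theorem~\ref{thm:weight}]
Let $\lambda(F)=\operatorname{Re}\Lambda(F)$ for real $F$. Since $m_0=1$, we have $\Lambda(1)=1$, which gives (W1).

For (W2), fix $W$ and $y_W$, and let $G=\ind_{R_i}(y_W,\zeta,\cdot)$. This function is zero or the indicator of a subcube, so $\sum_S|\widehat G(S)|\le1$. It depends on at most three variables, and they lie in different classes. Since $\pE G=0$,
$$\pE[\M G]=\sum_S\widehat G(S)\,\big(m_1^{|S|}-1\big)\,\pE y^S .$$
Applying Lemma~\ref{lem:filter} to $e^{\ii\pi y_j/2}=\ii y_j$ gives $|m_1-1|\le\e e^\delta\le2\e\le1$. Hence $|\pE[\M G]|\le(1+2\e)^3-1\le14\e$, and so $\lambda(\ind_{R_i})\le14\e$.

For (W3), let $F$ be real and nonzero. Take a representation $F=\sum_a\gamma_ae_{\theta^a}$ with nonzero coefficients, and let $B=\sum_a|\gamma_a|$. Let $X$ be the random function that equals $(\gamma_a/|\gamma_a|)\,e_{\theta^a}$ with probability $|\gamma_a|/B$. Then $\E X=F/B$ and $|X|^2=1$. Let $N=\lfloor(K\e)^{-1/2}\rfloor=2^{\Omega(n)}$, and let $X_1,\dots,X_N$ be independent copies of $X$. By linearity of $\Lambda$ and Proposition~\ref{prop:short},
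$$N+N(N-1)\,\frac{\lambda(F^2)}{B^2}=\E\operatorname{Re}\Lambda\big(|X_1+\dots+X_N|^2\big)\ge-K\e N^3\ge-N .$$
Therefore $\lambda(F^2)\ge-2B^2/(N-1)$, and we may let $B$ tend to $\|F\|$.

Thus $\lambda$ is an $\eta$-weight for $\Psi$ with $\eta=\max\{14\e,\,2/(N-1)\}=2^{-\Omega(n)}$. By Lemma~\ref{lem:face}, it yields an $\eta$-weight for $\Phi$. This concludes the proof.
\end{proof}

\section{Hardness of random 3-SAT}\label{sec:random}

It remains to combine Theorem~\ref{thm:weight} with the counting lemma.

\begin{thm}\label{thm:main}
For every $k\ge3$ and $\Delta>0$ there is $c>0$ such that a random $k$-CNF formula $\Phi$ of density $\Delta$ has the following property with probability $1-o(1)$. For every $w$, each cover tree of width $w$ for $\Phi$ has at least $2^{cn}/n^{8w}$ leaves.
\end{thm}

The expansion that we need goes back to~\cite{CS}. We include the short calculation.

\begin{lemma}\label{lem:expand}
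For every $\Delta>0$ there is $\kappa>0$ such that a random 3-CNF formula of density $\Delta$ is $(\kappa n,1.99)$-expanding with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Let $1\le s\le n/2$ and $v=\lfloor1.99s\rfloor$. The probability that some $s$ clauses lie within some $v$ variables is at most
$$\binom{\lfloor\Delta n\rfloor}{s}\binom nv\Big(\frac vn\Big)^{3s}\le\Big(\frac{e\Delta n}{s}\Big)^se^{2s}\Big(\frac{2s}n\Big)^{1.01s}\le\Big(50\Delta\Big(\frac sn\Big)^{0.01}\Big)^s .$$
Choose $\kappa\le\frac12$ with $50\Delta\kappa^{0.01}\le\frac12$. For $s\le\kappa n$ each of these bounds is at most $2^{-s}$, and each tends to $0$ for fixed $s$. So their sum is $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $k=3$, apply Lemma~\ref{lem:expand}, Theorem~\ref{thm:weight} and Lemma~\ref{lem:count}, decreasing $c$ to absorb the factor $22$.

For $k>3$, keep three uniformly chosen literals of each clause. The result is a random 3-CNF formula $\Phi'$ of density $\Delta$, and each falsifying set of $\Phi$ is contained in one of $\Phi'$. So every cover tree for $\Phi$ is also a cover tree for $\Phi'$.
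\end{proof}

Lemma~\ref{lem:sim} now gives the bounds announced in the introduction. In both corollaries, $k$, $\Delta$, $c$ and $\Phi$ are as in Theorem~\ref{thm:main}.

\begin{cor}[Hardness for cutting planes]\label{cor:cp}
With probability $1-o(1)$, every tree-like cutting-plane refutation of $\Phi$ has at least $2^{cn}/n^8=2^{\Omega(n)}$ lines, and every cutting-plane refutation of $\Phi$ in space $s$ has at least $2^{cn}/n^{8s}-1$ steps.
\end{cor}

\begin{cor}[Hardness for branch-and-bound]\label{cor:bb}
With probability $1-o(1)$, the following holds for all $g$ and $\rho$. If a BB tree $\T$ refutes $\Phi$ with cuts of rank $\rho$ and has at most $g$ non-simple branchings on each path, then $\T$ has at least $2^{cn}/n^{10(g+\rho+1)}$ leaves. In particular, every general BB tree proving that $P(\Phi)$ has no integer point has depth $\Omega(n/\log n)$.
\end{cor}

\begin{proof}
If $\T$ has $N$ leaves, then $N(2n+2)^{\rho+1}\ge2^{cn}/n^{8(g+1)}$. Since $2n+2\le n^2$, the first claim follows. A tree of depth $h$ has $N\le2^h$ and $g\le h$. Taking $\rho=0$ gives $h+10(h+1)\log_2n\ge cn$, which proves the second claim.
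\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AR} M.~Alekhnovich and A.~A. Razborov. Lower bounds for polynomial calculus: non-binomial case. In \emph{FOCS}, 2001.

\bibitem{BKS} B.~Barak, J.~A. Kelner, and D.~Steurer. Rounding sum-of-squares relaxations. In \emph{STOC}, 2014.

\bibitem{Bar} A.~Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

\bibitem{SP} P.~Beame, N.~Fleming, R.~Impagliazzo, A.~Kolokolova, D.~Pankratov, T.~Pitassi, and R.~Robere. Stabbing planes. In \emph{ITCS}, 2018.

\bibitem{BGHMP} J.~Buresh-Oppenheim, N.~Galesi, S.~Hoory, A.~Magen, and T.~Pitassi. Rank bounds and integrality gaps for cutting planes procedures. \emph{Theory of Computing}, 2, 2006.

\bibitem{CS} V.~Chv\'atal and E.~Szemer\'edi. Many hard examples for resolution. \emph{J. ACM}, 35(4), 1988.

\bibitem{DT} D.~Dadush and S.~Tiwari. On the complexity of branching proofs. In \emph{CCC}, 2020.

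\bibitem{DGGM} S.~Dantchev, N.~Galesi, A.~Ghani, and B.~Martin. Depth lower bounds in Stabbing Planes for combinatorial principles. \emph{Logical Methods in Computer Science}, 20(1), 2024.

\bibitem{dREGR} S.~F. de Rezende, D.~Engstr\"om, Y.~Ghannane, and K.~Risse. Superpolynomial length lower bounds for tree-like semantic proof systems with bounded line size. arXiv:2604.28172, 2026.

\bibitem{dRPR} S.~F. de Rezende, A.~Potechin, and K.~Risse. Clique is hard on average for unary Sherali--Adams. In \emph{FOCS}, 2023.

\bibitem{DDM} S.~S. Dey, Y.~Dubey, and M.~Molinaro. Lower bounds on the size of general branch-and-bound trees. \emph{Mathematical Programming}, 198(1):539--559, 2023.

\bibitem{EI} A.~Eskenazis and P.~Ivanisvili. Polynomial inequalities on the Hamming cube. \emph{Probability Theory and Related Fields}, 178, 2020.

\bibitem{FPPR} N.~Fleming, D.~Pankratov, T.~Pitassi, and R.~Robere. Random $\Theta(\log n)$-CNFs are hard for cutting planes. \emph{J. ACM}, 69(3), 2022.

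\bibitem{GP} M.~Gl\"aser and M.~E. Pfetsch. Sub-exponential lower bounds for branch-and-bound with general disjunctions via interpolation. In \emph{SODA}, 2024.

\bibitem{Gri} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoretical Computer Science}, 259, 2001.

\bibitem{HP} P.~Hrube\v s and P.~Pudl\'ak. Random formulas, monotone circuits, and interpolation. In \emph{FOCS}, 2017.

\bibitem{IPU} R.~Impagliazzo, T.~Pitassi, and A.~Urquhart. Upper and lower bounds for tree-like cutting planes proofs. In \emph{LICS}, 1994.

\bibitem{Kra} J.~Kraj\'i\v cek. Discretely ordered modules as a first-order extension of the cutting planes proof system. \emph{J. Symbolic Logic}, 63(4), 1998.

\bibitem{MTT} S.~Muroga, I.~Toda, and S.~Takasu. Theory of majority decision elements. \emph{J. Franklin Institute}, 271(5), 1961.

\bibitem{Pis} G.~Pisier. Remarques sur un r\'esultat non publi\'e de B.~Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1980--1981.

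\bibitem{RSSY} A.~Riazanov, A.~Sofronova, D.~Sokolov, and W.~Yuan. Searching for falsified clause in random $(\log n)$-CNFs is hard for randomized communication. arXiv:2507.12124, 2025.

\bibitem{Sch} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{FOCS}, 2008.

\bibitem{Sok} D.~Sokolov. Random $(\log n)$-CNF are hard for cutting planes (again). In \emph{STOC}, 2024.

\end{thebibliography}

\end{document}
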